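\documentclass[11pt,oneside]{amsart}
\usepackage{amssymb}
\usepackage[a4paper]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{org}{Organization}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}
\title[Density of Weyl sums]{Density of Weyl sums: recurrence and ergodicity for every irrational}
\author{Claude}
\date{Autonomous unpublished manuscript}

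\begin{abstract}
The partial sums of $\sum_j e^{2\pi i p(j)}$, for a real polynomial $p$, form a walk in the plane. Forrest, Fayad and Greschonig--Nerurkar--Voln\'y showed that for quadratic $p$ this walk is typically dense, provided the leading coefficient is very well approximable by rationals. We remove the Diophantine assumption and the restriction on the degree. For every $d\ge2$ and every irrational leading coefficient, we prove that the Weyl sums cocycle is ergodic. In particular, for almost every polynomial of degree $d\ge 2$, the Weyl sums are dense in $\C$. The proof for $d\geq 3$ rests on a small-ball lower bound of Gaussian order for quadratic exponential sums with arbitrary unimodular weights, which we obtain by showing that their scaling limits have topologically stable zeros.
\end{abstract}
\maketitle

\section{Introduction}

A Weyl sum of length $n$ typically has size $\sqrt n$, just like a planar random walk. The random walk is recurrent, but only by a logarithmic margin, so the size of the sums does not decide whether they come back. In this work we show that they do, and that they visit every disc in the plane.

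\subsection{Three notions of recurrence}
Write $e(t)=e^{2\pi i t}$ and $\T=\R/\Z$. Fix $d\ge2$ and an irrational $\alpha$. For $x=(x_0,\dots,x_{d-1})\in\T^d$ set
\[
p_x(j)=x_0+x_1j+\dots+x_{d-1}j^{d-1}+\alpha j^d,\qquad c_j=e(p_x(j)),\qquad S_n(x)=\sum_{0\le j<n}c_j .
\]
Let $T$ be the affine map of $\T^d$ given by $p_{Tx}(j)=p_x(j+1)$. It preserves the Haar measure $\mu$, and it is ergodic by Weyl's equidistribution theorem. We have $S_{m+n}=S_m+S_n\circ T^m$, and the \emph{Weyl sums cocycle} $S_n$ is generated by the skew product
\[
\widetilde T:\T^d\times\C\to\T^d\times\C,\qquad \widetilde T(x,w)=(Tx,\,w+e(x_0)),
\]
which preserves $\mu\times\mathrm{Leb}$. There are three natural properties to ask for:
\begin{itemize}
\item \textbf{\emph{Recurrence:}} $\liminf_n|S_n(x)|<\infty$ for almost every $x$.
\item \textbf{\emph{Density:}} $\{S_n(x)\}_{n\ge1}$ is dense in $\C$ for almost every $x$.
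\item \textbf{\emph{Ergodicity:}} every $\widetilde T$-invariant set is null or conull.
\end{itemize}
They are related by the following standard facts, see \cite[Chapters 3 and 5]{Sch77} and \cite[Chapters 1 and 8]{Aar97}. A point $w\in\C$ is an \emph{essential value} if, whenever $\mu(F)>0$ and $\varepsilon>0$, there is $n\in\Z$ with $\mu(F\cap T^{-n}F\cap\{|S_n-w|<\varepsilon\})>0$.

\begin{fact}\label{fact}
\begin{enumerate}
\item Recurrence implies that $\widetilde T$ is conservative. In that case, for every measurable $F$ and almost every $x\in F$, there is $n\ge1$ with $T^nx\in F$ and $|S_n(x)|<1$.
\item The essential values form a closed subgroup of $\C$, which equals $\C$ if and only if $\widetilde T$ is ergodic.
\item If a compact set $A\subset\C$ contains no essential value, then there is $F$ with $\mu(F)>0$ such that $S_n(x)\notin A$ whenever $x,T^nx\in F$.
\item If $\widetilde T$ is conservative and ergodic, then density holds.
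\end{enumerate}
\end{fact}

For $d=2$, the density problem was studied by Forrest \cite{For96,For00}, who solved it for a class of very well approximable $\alpha$. Fayad \cite{Fay06} and Greschonig, Nerurkar and Voln\'y \cite{GNV07} proved ergodicity for residual sets of $\alpha$. These works leave open the case of a general irrational $\alpha$, and even that of a Lebesgue typical one. In higher degree, Chen and Shparlinski \cite{CS21} showed that $\liminf|S_n|=0$ on a residual set of coefficients of positive Hausdorff dimension. To our knowledge, for $d\ge 3$ it was not known whether this happens on a set of positive measure.

\subsection{Main results: ergodicity and small values}
Our main theorem settles the problem for all $\alpha$ and all $d$.

\begin{thm}\label{thm:main}
Let $d\ge2$ and let $\alpha$ be irrational. Then $\widetilde T$ is conservative and ergodic. Consequently, for almost every $(x_1,\dots,x_{d-1})$, the sums
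\[
\sum_{j=1}^{n}e\big(x_1j+\dots+x_{d-1}j^{d-1}+\alpha j^d\big),\qquad n\ge1,
\]
are dense in $\C$.
\end{thm}

Neither hypothesis can be dropped. For rational $\alpha$ the map $T$ is not ergodic, and for $d=1$ the sums are bounded. Fubini's theorem gives:

\begin{cor}
Let $d\ge2$. For almost every $(x_1,\dots,x_d)\in\T^d$, the Weyl sums $\sum_{j\le n}e(x_1j+\dots+x_dj^d)$ are dense in $\C$. In particular, the lower limit of their moduli is $0$.
\end{cor}

For $d\ge3$ no limit law for $S_n/\sqrt n$ is known to us. We replace it by the following statement, which allows arbitrary weights and uses only two random coefficients.

\begin{thm}\label{thm:zeros}
For every $\eta>0$ there are $K$ and $N_0$ with the following property. Let $N\ge N_0$, let $|a_j|=1$, and put $c_j=a_je(x_1j+x_2j^2)$ with $(x_1,x_2)$ uniform in $\T^2$. Then, with probability at least $1-\eta$:
\begin{enumerate}
\item $|\sum_{0\le j<n}c_j|\le K\sqrt N$ for all $n\le N$.
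\item There are intervals $I,J\subset[0,N]$ of length $N/K$, with $\min J-\max I\ge N/K$, such that for all integers $m\in I$ and $n\in J$ the function
\[
D_{m,n}(y)=\sum_{m\le j<n}c_j\,e\Big(y_1\frac jN+y_2\frac{j^2}{N^2}\Big)
\]
has a zero in $[-K,K]^2$.
\end{enumerate}
Consequently, there is an absolute $c>0$ such that for all large $N$ and all $0<\rho\le\sqrt N$,
\[
\frac1{N^2}\sum_{\substack{0\le m<n\le N\\ n-m\ge cN}}\mathbb P\Big(\Big|\sum_{m\le j<n}c_j\Big|\le\rho\Big)\ge c\,\frac{\rho^2}{N}.
\]
\end{thm}

The order $\rho^2/N$ is that of a planar Gaussian of variance $N$.

\subsection{Discussion and further questions}
In Theorem \ref{thm:zeros} the endpoints of the sum are allowed to move, and the proof uses this freedom in an essential way.

\begin{question}
Does $\mathbb P(|\sum_{j<N}c_j|\le\rho)\ge c\rho^2/N$ hold for all unimodular weights, all large $N$ and all $\rho\le\sqrt N$?
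\end{question}

If only $x_1$ is random the answer is negative, because of Kahane's ultraflat polynomials \cite{Kah80}. Our argument also gives no rate in Theorem \ref{thm:main}. It says nothing about monomial phases $\alpha j^d$, which correspond to a null set of $x$.

\subsection{Strategy of the proof of Theorem \ref{thm:main}}
We first prove recurrence, and then upgrade it to ergodicity.
\begin{itemize}
\item \textbf{Step 1}: A variance computation shows that every scaling limit of the walk in Theorem \ref{thm:zeros} is a nowhere constant path. At a typical time its increments point in all directions (Lemmas \ref{lem:limits} and \ref{lem:tangent}).
\item \textbf{Step 2}: If the limits of the functions $D_{m,n}$ had no stable zeros, their mean rate of winding would not depend on the endpoints. This is impossible, since a short sum winds at its own frequency (Proposition \ref{prop:vortex}).
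\item \textbf{Step 3}: A transient walk spends time $O(\rho^2)$ in a disc of radius $\rho$. For $d\ge3$ this contradicts Theorem \ref{thm:zeros}, applied at many scales. For $d=2$ we use the approximate symmetries of the walk instead (Proposition \ref{prop:rec}).
\item \textbf{Step 4}: If $\widetilde T$ is not ergodic, then at a return time $n$ the sum $S_n$ stays bounded under perturbations of $x_1$ of size almost $1/n$. We call such times \emph{flat}. This forces the walk to have a very small range (Lemmas \ref{lem:returnflat} and \ref{lem:range}).
\item \textbf{Step 5}: A small range requires returns at nearly all scales, whereas flat times are rare at a positive proportion of the scales (Proposition \ref{prop:flat}).
\end{itemize}

\subsection{Further related works}
The counting principle in Step 3 is due to Schmidt \cite{Sch98} and Conze \cite{Con99}, who deduced recurrence of planar cocycles from small-ball lower bounds, and in particular from a central limit theorem. The reflection symmetry of quadratic sums was exploited by Forrest \cite{For00}. The idea of varying the linear coefficient to steer the value of a sum appears in \cite{For00,Fay06}. The quadratic case also relies on the classical estimate of Hardy and Littlewood \cite{HL14}.

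For unweighted quadratic sums with random $\alpha$, the scaling limit of the walk was identified by Cellarosi and Marklof \cite{CM16} through homogeneous dynamics. In every degree, Chen, Kerr, Maynard and Shparlinski \cite{CKMS23} proved that almost every Weyl sum has order exactly $\sqrt n$ infinitely often.

\begin{org}
Section \ref{sec:limits} constructs the scaling limits, and Section \ref{sec:zeros} proves Theorem \ref{thm:zeros}. Recurrence is established in Section \ref{sec:rec}. Section \ref{sec:flat} deals with flat times, and Section \ref{sec:erg} completes the proof of Theorem \ref{thm:main}.
\end{org}

Throughout, \emph{summation by parts} refers to the bound
\[
\Big|\sum_{m\le j<n}c_jw_j\Big|\le\Big(\max_j|w_j|+\sum_j|w_{j+1}-w_j|\Big)\max_{m\le l\le n}\Big|\sum_{m\le j<l}c_j\Big| .
\]

\section{Scaling limits of weighted quadratic sums}\label{sec:limits}

Let $\cC$ be the space of continuous paths $B:[0,1]\to\C$ with $B(0)=0$, with the supremum norm. For $w\in C^1$ define
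\[
\int_s^tw\,dB:=w(t)B(t)-w(s)B(s)-\int_s^tB(\xi)w'(\xi)\,d\xi .
\]
The additive group $V$ of real polynomials of degree at most $2$ acts continuously on $\cC$ by $(P\cdot B)(t)=\int_0^te(P)\,dB$. For $y=(y_1,y_2)$ put
\[
P_y(\xi)=y_1\xi+y_2\xi^2,\qquad u_{s,t}(y)=\int_s^te(P_y)\,dB .
\]
The function $u_{s,t}$ is entire in $y$, and it depends continuously on $(s,t,B)$, locally uniformly in $y$. For real $y_2$, the function $u_{s,t}(\cdot,y_2)$ is the Fourier transform of a distribution supported between $s$ and $t$. Hence
\begin{equation}\label{eq:nonzero}
u_{s,t}(\cdot,y_2)\not\equiv0\quad\text{if $B$ is not constant between $s$ and $t$.}
\end{equation}
We call $B$ \emph{nowhere constant} if it is constant on no interval, and \emph{planar} if its image is not contained in a line through $0$. We also set
\[
Z_{s,\delta}B(\xi)=\delta^{-1/2}\big(B(s+\delta\xi)-B(s)\big),\qquad 0\le\xi\le1 .
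\]

\subsection{The class of limit laws}
Let $a=(a_j)$ be unimodular and let $c_j=a_je(x_0+x_1j+x_2j^2)$, with $(x_0,x_1,x_2)$ uniform in $\T^3$. Let $\nu_{N,a}$ be the law of the polygonal path $B_N(t)=\sqrt N\int_0^tc_{\lfloor N\xi\rfloor}\,d\xi$. Note that
\begin{equation}\label{eq:discrete}
\int_s^tw\,dB_N=\frac1{\sqrt N}\sum_{sN\le j<tN}c_j\,w(j/N)+O\big(\|w\|_{C^1}N^{-1/2}\big).
\end{equation}
Let $\cM$ be the set of all weak limits of sequences $\nu_{N_i,a^{(i)}}$ with $N_i\to\infty$.

\begin{lem}\label{lem:limits}
The family $\{\nu_{N,a}\}$ is tight, and $\cM$ is compact. If $B\sim\nu\in\cM$, then:
\begin{enumerate}
\item $\nu$ is $V$-invariant.
\item The law of $Z_{s,\delta}B$ belongs to $\cM$, whenever $0\le s<s+\delta\le1$.
\item $B$ is almost surely nowhere constant and planar.
\end{enumerate}
\end{lem}

\begin{proof}
The system $j_1+j_2=j_3+j_4$, $j_1^2+j_2^2=j_3^2+j_4^2$ forces $\{j_1,j_2\}=\{j_3,j_4\}$. Therefore $\E|B_N(t)-B_N(s)|^4\le2|t-s|^2$, and tightness follows from Kolmogorov's criterion. The set $\cM$ is closed, hence compact.

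By \eqref{eq:discrete}, $P\cdot B_N$ is within $O_P(N^{-1/2})$ of the path built from $c_je(P(j/N))$, which again has law $\nu_{N,a}$. This gives (1). If $sN$ and $\delta N$ are integers, then $Z_{s,\delta}B_N$ has law $\nu_{\delta N,a'}$ with $a'_j=a_{j+sN}$. Since $Z_{s,\delta}B$ is continuous in $(s,\delta,B)$, Item (2) follows.

For (3), fix $s<t$ and $L>0$, and consider the continuous functional
\[
Q_L(B)=\int_\R|u_{s,t}(y_1,0)|^2\,L^{-1}e^{-\pi y_1^2/L^2}\,dy_1 .
\]
By \eqref{eq:discrete}, $Q_L(B_N)^{1/2}=Q^{1/2}+O_L(N^{-1/2})$, where
\[
Q=\frac1N\sum_{sN\le j,j'<tN}c_j\overline{c_{j'}}\,e^{-\pi L^2(j-j')^2/N^2}.
\]
The frequencies $(j-j',j^2-j'^2)$ with $j\ne j'$ are distinct and nonzero. Hence $\E Q\to t-s$, and
\[
\operatorname{Var}Q\le\frac1N\sum_{h\ne0}e^{-2\pi L^2h^2/N^2}\le\frac1L .
\]
By Chebyshev's inequality, $\nu(Q_L<(t-s)/2)\le4L^{-1}(t-s)^{-2}$. If $B$ is constant on $[s,t]$ then $Q_L(B)=0$. Letting $L\to\infty$ and taking rational $s,t$, we see that $B$ is almost surely nowhere constant.

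For such $B$, the analytic function $y_1\mapsto u_{2/3,1}(y_1,0)\overline{u_{0,1/3}(y_1,0)}$ is nonzero by \eqref{eq:nonzero}, and its spectrum lies in $[1/3,1]$. So it is not a real function, and its imaginary part vanishes only on a discrete set. By (1) and Fubini's theorem, its value at $y_1=0$ is almost surely not real. Thus $B$ is planar.
\end{proof}

\begin{lem}\label{lem:uniform}
Let $\cO_1\subset\cO_2\subset\cdots$ be open subsets of $\cC$ whose union has full measure for every $\nu\in\cM$, and let $\eta>0$. Then there is $K$ such that $\nu(\cO_K)\ge1-\eta$ for all $\nu\in\cM$, and for all $\nu=\nu_{N,a}$ with $N\ge K$.
\end{lem}

\begin{proof}
Otherwise, choose a counterexample $\nu_K$ for each $K$. A subsequence converges to some $\nu\in\cM$. By the portmanteau theorem, $\nu(\cO_{K})\le1-\eta$ for every $K$, a contradiction.
\end{proof}

\subsection{Tangent paths}
For $0<s<1$, let $\Theta(B,s)\subset\cC$ be the closed set of limit points of the sequence $Z_{s,1/n}B$. We call $s$ \emph{regular} for $B$ if $\Theta(B,s)$ contains a planar path and is invariant under multiplication by unimodular constants.

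\begin{lem}\label{lem:tangent}
Let $\nu\in\cM$. Every $s\in(0,1)$ outside a countable set is regular for $\nu$-almost every $B$.
\end{lem}

\begin{proof}
Apply Lemma \ref{lem:uniform} to the sets of paths at distance more than $1/K$ from the closed set of non-planar paths. Together with tightness, this gives a compact set of planar paths which has measure at least $1-\eta$ for every law in $\cM$. By Lemma \ref{lem:limits}(2), with probability at least $1-\eta$ the sequence $Z_{s,1/n}B$ visits this set infinitely often. As $\eta$ is arbitrary, $\Theta(B,s)$ almost surely contains a planar path.

For the invariance we argue as in \cite{PS71}. Let $V_s=\{P\in V:P(s)=0\}$, and let $f\in L^2(\nu)$ be $V_s$-invariant. The constants in $V$ act through the circle, by $B\mapsto e(\theta)B$. Let $f=\sum_kf_k$ be the corresponding Fourier decomposition. Then $f_k(P\cdot B)=e(kP(s))f_k(B)$ for $P\in V$. The characters $P\mapsto e(kP(s))$ with $k\ne0$ are distinct for distinct pairs $(k,s)$, and $L^2(\nu)$ is separable. So for $s$ outside a countable set, every such $f$ equals $f_0$.

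Fix such an $s$. For $P\in V_s$, integration by parts gives
\[
\|Z_{s,\delta}(P\cdot B)-Z_{s,\delta}B\|\le C_P\,\delta\,\|Z_{s,\delta}B\| .
\]
Applying this to $\pm P$ we get $\Theta(P\cdot B,s)=\Theta(B,s)$. For open $O\subset\cC$, the set $\{B:\Theta(B,s)\cap O\ne\emptyset\}$ is analytic, hence measurable, and it is $V_s$-invariant. So it is invariant under the circle, up to null sets. Letting $O$ run over a countable base, we find that almost surely $e(\theta)\Theta(B,s)=\Theta(B,s)$ for all rational $\theta$. Since $\Theta(B,s)$ is closed, the same holds for all $\theta$.
\end{proof}

\section{Stable zeros}\label{sec:zeros}

We say that $B\in\cC$ \emph{has a vortex} if, for some $0<s<t<1$, there is a loop in $\R^2$ along which $u_{s,t}$ does not vanish and has nonzero winding number. The following statement is deterministic.

\begin{prop}\label{prop:vortex}
Let $B\in\cC$ be nowhere constant, with two regular points $0<s_0<t_0<1$. Suppose that $P_{(R_n,0)}\cdot B\to B$ for some sequence $R_n\to\infty$. Then $B$ has a vortex.
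\end{prop}

\subsection{Curves of zeros}
We first show that a curve of zeros can be turned into a vortex by moving the endpoints.

\begin{lem}\label{lem:discrete}
Suppose that $B$ is nowhere constant and has no vortex. Let $s$ be regular for $B$, and let $t\in(0,1)\setminus\{s\}$. Then the zeros of $u_{s,t}$ in $\R^2$ are isolated.
\end{lem}

\begin{proof}
Write $u=u_{s,t}$ and suppose otherwise. By the curve selection lemma, the zero set contains an analytic arc $H$. By \eqref{eq:nonzero} it is not horizontal, so after shrinking it is a graph $y_1=h(y_2)$ with $h$ analytic.

Near $H$ write $u=(y_1-h(y_2))^kg$, where $g$ is analytic and not identically zero on $H$. The function $u$ solves $\partial_1^2u=2\pi i\,\partial_2u$. If $k\ge2$, the left side vanishes along $H$ to order exactly $k-2$, and the right side to order at least $k-1$. Hence $k=1$. Shrinking again, we may assume that $g$ has no zeros. On $H$ define
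\[
\varphi(y)=\frac{e(P_y(s))}{g(y)},\qquad \psi(y)=\frac{e(P_y(t))}{g(y)} .
\]

\smallskip
\noindent\emph{Claim. For every $Z\in\Theta(B,s)$ and $\kappa\ge0$ there is $b\in\C$ with $|b|=\kappa$ such that, for every $a\in Z([0,1])$, the function $\im(b\psi-a\varphi)$ does not take both signs on $H$.}
\smallskip

Choose $\delta_n\to0$ with $Z_{s,\delta_n}B\to Z$, and put $r_n=\sqrt{\delta_n}$. Let $t_n\ge t$ be the first time with $|B(t_n)-B(t)|=\kappa r_n$. Since $B$ is nowhere constant, $t_n$ exists for large $n$, and $t_n\to t$. Pass to a subsequence along which $(B(t_n)-B(t))/r_n$ converges, and call the limit $b$. Given $a=Z(\xi)$, put $s_n=s+\xi\delta_n$. Integration by parts on $[s,s_n]$ and $[t,t_n]$ gives, locally uniformly in $y$,
\[
u_{s_n,t_n}(y)=u(y)+r_n\big(b\,e(P_y(t))-a\,e(P_y(s))\big)+o(r_n).
\]
Therefore, at the point $y=(h(y_2)+r_nv,\,y_2)$, and locally uniformly in $(v,y_2)$,
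\[
\frac{u_{s_n,t_n}(y)}{r_n\,g(y)}\longrightarrow v+(b\psi-a\varphi)(h(y_2),y_2).
\]
Suppose that $\im(b\psi-a\varphi)$ has opposite signs at heights $y_2'<y_2''$. For large $L$, the limit maps the four sides of $[-L,L]\times[y_2',y_2'']$ into the four open coordinate half-planes, in cyclic order. So it has winding number $\pm1$. Since $g$ has no zeros, $u_{s_n,t_n}$ has winding number $\pm1$ along the corresponding loop for large $n$. This is a vortex, and the claim follows.

Take $\kappa=0$ in the claim. As $s$ is regular, $a\ne0$ can have any argument. Hence the ratio of any two values of $\varphi$ is real, and by continuity $\varphi=\omega|\varphi|$ for a constant $\omega$. Putting $\Delta(y)=P_y(t)-P_y(s)$, we get
\[
\im(b\psi-a\varphi)=|\varphi|\,\big(\im(\omega b\,e(\Delta))-\im(\omega a)\big).
\]
By rotating a planar path, we find $Z\in\Theta(B,s)$ and $\kappa>0$ such that $\im(\omega Z)$ takes all values in $[-\kappa,\kappa]$. Let $b$ be given by the claim. If $\Delta$ were not constant on $H$, then $\im(\omega b\,e(\Delta))$ would take two different values in $[-\kappa,\kappa]$. Choosing $\im(\omega a)$ strictly between them would contradict the claim. So $\Delta$ is constant, and $H$ lies on a line $y_1=\lambda-(s+t)y_2$.

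Along this line, $e(-P_y(s))\,\partial_1u(y)$ is the entire function
\[
G(y_2)=2\pi i\int_s^t\xi\,e(\lambda(\xi-s))\,e\big(y_2(\xi-s)(\xi-t)\big)\,dB(\xi).
\]
On $H$ it equals $1/\varphi$, so $\omega G$ is real on $\R$. We have $(\xi-s)(\xi-t)\le0$ between $s$ and $t$, so $|G(z)|\le C(1+|z|)$ in the lower half-plane. By reflection and Liouville's theorem, $G$ is a polynomial.

Finally, $G(-iL)=\int_s^t\chi_L\,d\widetilde B$, where $\widetilde B$ is a continuous path independent of $L$, and $\chi_L(\xi)=e^{2\pi L(\xi-s)(\xi-t)}$. Thus $G(-iL)=\widetilde B(t)-\widetilde B(s)-\int_s^t\widetilde B\,d\chi_L$. The function $\chi_L$ equals $1$ at both endpoints, is monotone on each half of the interval, and tends to $0$ in the interior as $L\to\infty$. So the last integral tends to $\widetilde B(t)-\widetilde B(s)$, and $G(-iL)\to0$. Hence $G\equiv0$, which contradicts $G=1/\varphi$ on $H$.
\end{proof}

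\subsection{Mean motion}

\begin{proof}[Proof of Proposition \ref{prop:vortex}]
Suppose that $B$ has no vortex. Consider the pairs $s_0\le s<t\le t_0$ with $s=s_0$ or $t=t_0$. For each of them, the zeros of $u_{s,t}=-u_{t,s}$ are isolated, by Lemma \ref{lem:discrete}. Their complement is path connected, and it carries a continuous branch of $\arg u_{s,t}$ because there is no vortex. By assumption,
\begin{equation}\label{eq:recur}
u_{s,t}(y+(R_n,0))\to u_{s,t}(y),
\end{equation}
uniformly in $s,t$ and locally uniformly in $y$. For $y$ with $u_{s,t}(y)\ne0$ and for large $n$, define
\[
W_n(s,t;y)=\arg u_{s,t}(y+(R_n,0))-\arg u_{s,t}(y),\qquad \mathfrak m(s,t)=\limsup_n\frac{W_n(s,t;y)}{R_n}.
\]
The number $\mathfrak m(s,t)$ does not depend on $y$. Indeed, join $y$ to $y'$ by a path avoiding the zeros. Applying \eqref{eq:recur} along this path gives $W_n(s,t;y)-W_n(s,t;y')\to0$.

We claim that $\mathfrak m(s_0,\cdot)$ is locally constant on $(s_0,t_0]$. Fix $t_1$, and choose $y$ with $w:=u_{s_0,t_1}(y)\ne0$. Let $I$ be a relatively open interval around $t_1$ on which $|u_{s_0,t}(y)-w|<|w|/2$. By \eqref{eq:recur}, for large $n$ and all $t\in I$, the values of $u_{s_0,t}$ at $y$ and at $y+(R_n,0)$ lie in the disc $|z-w|<|w|$. So $W_n(s_0,t;y)\notin\pi+2\pi\Z$. For fixed $n$ this quantity is continuous in $t\in I$, since a path avoiding the zeros of $u_{s_0,t}$ also avoids them for nearby $t$. Hence it varies by less than $2\pi$ on $I$, which proves the claim. In the same way, $\mathfrak m(\cdot,t_0)$ is locally constant on $[s_0,t_0)$. Thus $\mathfrak m$ takes a single value on all the pairs under consideration.

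On the other hand, for an absolute constant $C$,
\begin{equation}\label{eq:motion}
|\mathfrak m(s,t)-2\pi s|\le C(t-s).
\end{equation}
To see this, choose $y_2$ such that $u_{s,t}(\cdot,y_2)$ has no real zeros, and let
\[
f(z)=e(-sz)\,u_{s,t}(z,y_2)/u_{s,t}(0,y_2).
\]
Then $f(0)=1$ and $|f(z)|\le C_f(1+|z|)e^{2\pi(t-s)|z|}$. By Jensen's formula for $f(z)+\overline{f(\bar z)}$, the function $\operatorname{Re}f$ has at most $C(t-s)R+O_f(\log R)$ zeros in $[0,R]$. Between consecutive zeros, $\arg f$ changes by at most $\pi$. This gives \eqref{eq:motion}.

Letting $t\downarrow s_0$ with $s=s_0$, and then $s\uparrow t_0$ with $t=t_0$, we get $2\pi s_0=\mathfrak m(s_0,t_0)=2\pi t_0$, a contradiction.
\end{proof}

\subsection{Back to finite sums}

\begin{proof}[Proof of Theorem \ref{thm:zeros}]
Let $\nu\in\cM$. By Lemmas \ref{lem:limits} and \ref{lem:tangent}, and by Poincar\'e recurrence for $B\mapsto P_{(1,0)}\cdot B$, almost every $B$ satisfies the hypotheses of Proposition \ref{prop:vortex}. So almost every $B$ has a vortex.

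Let $\cO_K$ be the set of $B$ with $\|B\|<K$ for which the following holds. There are $s\ge0$, $t\in[s+2/K,1-1/K]$ and a loop in $[-K,K]^2$ such that, for all $s'\in[s,s+1/K]$ and $t'\in[t,t+1/K]$, the function $u_{s',t'}$ has modulus greater than $1/K$ and nonzero winding number along the loop. These sets are open and increasing, and their union contains every path with a vortex. Choose $K$ by Lemma \ref{lem:uniform}.

Suppose that $B_N\in\cO_K$. Then (1) holds. By \eqref{eq:discrete}, $D_{m,n}=\sqrt N\,u_{m/N,n/N}+O_K(1)$ on $[-K,K]^2$. So for large $N$, and for $m/N\in[s,s+1/K]$ and $n/N\in[t,t+1/K]$, the function $D_{m,n}$ has nonzero winding number along the loop. It therefore has a zero in the square, which is (2). The phase $x_0$ affects neither statement.

By (1) and summation by parts, $|\nabla D_{m,n}|\le C_K\sqrt N$ on $\Omega=[-K-1,K+1]^2$. Hence (1) and (2) imply that
\begin{equation}\label{eq:area}
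\mathrm{Leb}\{y\in\Omega:|D_{m,n}(y)|\le\rho\}\ge c_K\frac{\rho^2}N\qquad(m\in I,\ n\in J,\ 0<\rho\le\sqrt N).
\end{equation}
The law of $D_{m,n}(y)$ does not depend on $y$. The last assertion follows by taking $\eta=1/2$, summing \eqref{eq:area} over $m,n$, and taking expectations.
\end{proof}

\section{Recurrence}\label{sec:rec}

We return to the notation of the introduction.

\begin{prop}\label{prop:rec}
For almost every $x$, we have $|S_n(x)|\le1$ for infinitely many $n$.
\end{prop}

Suppose not. Then for some $M$, the set $F=\{x:|S_n(x)|>1\text{ for all }n\ge M\}$ has positive measure. It is invariant under translations in $x_0$. If $T^nx\in F$ and $n'\ge n+M$, then $|S_{n'}(x)-S_n(x)|>1$. Covering by squares of side $1/2$, we get for every $x$, every $w\in\C$ and every $\rho\ge1$,
\begin{equation}\label{eq:count}
\#\{n\ge0:T^nx\in F,\ |S_n(x)-w|\le\rho\}\le CM\rho^2 .
\end{equation}
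By Birkhoff's theorem, almost every $x$ has the following property.
\begin{itemize}
\item[$(\ast)$] For every $L$ and all large $N$, each block of at least $N$ consecutive integers in $[0,LN]$ has a proportion at least $\mu(F)/2$ of times $n$ with $T^nx\in F$.
\end{itemize}
We show that \eqref{eq:count} and $(\ast)$ are incompatible.

\subsection{The case $d\ge3$}
Put $\pi_n(\rho)=\mu\{x:T^nx\in F,\ |S_n(x)|\le\rho\}$. By \eqref{eq:count}, $\sum_n\pi_n(\rho)\le CM\rho^2$.

Apply Theorem \ref{thm:zeros} with $\eta=1/4$, conditionally on all coordinates other than $x_1,x_2$. Here $D_{m,n}(y)=S_{n-m}(T^mx^y)$, where $x^y=x+(0,y_1/N,y_2/N^2,0,\dots,0)$. For large $N$, on a set of $x$ of measure at least $1/2$, the bound \eqref{eq:area} holds and, by $(\ast)$, a proportion at least $\mu(F)/2$ of the $n\in J$ satisfy $T^nx\in F$. So for some $c>0$ independent of $N$ and of $\rho\le\sqrt N$,
\[
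\int_\Omega\ \sum_{\substack{0\le m<n\le N\\ n-m\ge N/K}}\mu\{x:T^nx\in F,\ |S_{n-m}(T^mx^y)|\le\rho\}\,dy\ge cN\rho^2 .
\]
The vector $T^nx^y-T^nx$ does not depend on $x$, and all of its coordinates except the zeroth are $O_K(1/N)$. Translations are continuous in $L^1$, and $F$ is invariant in the zeroth coordinate. So we may replace $T^nx\in F$ by $T^nx^y\in F$, with an error $o(1)$ that is uniform in $m,n,y,\rho$. Each term then equals $\pi_{n-m}(\rho)$. Hence, for some $c'>0$,
\[
\sum_{N/K\le n\le N}\pi_n(\rho)\ge c'\rho^2-o(N).
\]
Fix $r$, take $\rho=\sqrt N$, and apply this with $(2K)^iN$ in place of $N$, for $0\le i<r$. The ranges of $n$ are disjoint. Letting $N\to\infty$ gives $rc'\le CM$, which is false for large $r$.

\subsection{The case $d=2$}
Let $\beta=2\alpha$, and let $q<q^+$ denote consecutive denominators of convergents of $\beta$. Write $q\beta\equiv\varepsilon\pmod 1$ with $|\varepsilon|\le1/q^+$. Any $q$ consecutive multiples of $\beta$ come within $2/q$ of every point of $\T$. The estimate of Hardy and Littlewood \cite{HL14} (see also \cite{FJK77}) states that, with an absolute constant,
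\begin{equation}\label{eq:HL}
|S_n(x)|\le C\Big(\frac n{\sqrt q}+\sqrt q\Big)\qquad\text{for all $x$ and $n$.}
\end{equation}

\subsubsection{Unbounded partial quotients}
Let $q\to\infty$ with $q\varepsilon\to0$, and put $\phi=\alpha q^2+qx_1$. Then
\[
p_x(j+mq)-p_x(j)\equiv m\phi+mj\varepsilon+\tbinom m2q\varepsilon\pmod 1 .
\]
By \eqref{eq:HL} and summation by parts, $S_{(m+1)q}-S_{mq}=e(m\phi)S_q+o(\sqrt q)$ for each fixed $m$, uniformly in $x$. Fix $r$. On the set of measure $1/2$ where $\operatorname{dist}(\phi,\Z)\ge1/4$, summing the geometric series gives $\max_{n\le rq}|S_n|\le C\sqrt q$ for large $q$, with $C$ independent of $r$. Now $(\ast)$ and \eqref{eq:count} give $r\mu(F)\le CM$, which is false for large $r$.

\subsubsection{Bounded partial quotients}
Here \eqref{eq:HL} gives $|S_n(x)|\le C_0\sqrt n$. We prove the following by induction on $r\ge 0$.

\smallskip
\noindent\emph{There is an integer $L$ such that, for all large $N$ and every $x$, there are $2^r$ disjoint blocks of $N$ consecutive integers in $[1,LN]$ on which $S_n(x)$ stays in one disc of radius $(C_0+1-2^{-r})\sqrt N$.}
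\smallskip

For $r=0$ take the block $[1,N]$. Assume the statement for $r$, and let $\kappa>0$ be small. There is a convergent denominator comparable to $N/\kappa$. So for some $L'=L'(L,\kappa,\beta)$ we can find $m\in(LN,L'N]$ with
\[
x_1+(2m-1)\alpha\equiv\tfrac12+\delta\pmod1,\qquad|\delta|\le\kappa/N .
\]
Since $p_x(m+j)-p_x(m-1-j)=(2j+1)(x_1+(2m-1)\alpha)$, summation by parts gives, for $0\le i\le LN$,
\[
|S_{m+i}-S_{m-i}|=\Big|\sum_{0\le j<i}c_{m+j}\big(1-e(-(2j+1)\delta)\big)\Big|\le CC_0\,\kappa L^{3/2}\sqrt N .
\]
Choose $\kappa$ so that this is at most $2^{-r-1}\sqrt N$. If $J$ runs over the blocks for $T^mx$, then the blocks $m+J$ and $m-J$ satisfy the statement for $x$ and $r+1$, with $L+L'$ in place of $L$.

Now $(\ast)$ and \eqref{eq:count} give $2^r\mu(F)\le C(C_0+1)^2M$, which is false for large $r$. This completes the proof of Proposition \ref{prop:rec}.\qed

\section{Flat times}\label{sec:flat}

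\begin{defn}
An integer $n\ge1$ is \emph{$k$-flat} for $x$ if
\[
\Big|\sum_{0\le j<n}c_j\,(j/n)^l\Big|\le n^{1/k}\qquad\text{for all }0\le l\le k .
\]
We write $E_{k,i}$ for the set of $x$ that have a $k$-flat time in $[2\cdot4^i,4^{i+1}]$.
\end{defn}

The condition becomes stronger as $k$ grows.

\begin{prop}\label{prop:flat}
For every $\eta>0$ there is $k$ such that the set $\{i:\mu(E_{k,i})\le\eta\}$ has positive upper density.
\end{prop}

\subsection{The case $d\ge3$}
Let $\cO_k$ be the set of $B\in\cC$ such that $\max_{l\le k}|\int_0^t\xi^l\,dB|>1/k$ for all $t\in[1/2,1]$. These sets are open and increasing. If $B$ lies in none of them, then by compactness there is $t\ge1/2$ for which all the integrals vanish, and so $B$ is constant on $[0,t]$. Hence Lemma \ref{lem:uniform} applies, and we take $k\ge3$ as it provides. If $x\in E_{k,i}$ and $N=4^{i+1}$ is large, then $B_N\notin\cO_k$ by \eqref{eq:discrete}. Conditioning on $x_3,\dots,x_{d-1}$, we get $\mu(E_{k,i})\le\eta$ for all large $i$.

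\subsection{The case $d=2$}
Here we show that $E_{k,i}$ is often empty. We keep the notation $\beta,q,q^+,\varepsilon$.

\begin{lem}\label{lem:short}
For every $A\ge2$ there are $k_A$ and $\gamma_A>0$ such that, for large $q$, all $x$ and all $2q\le n\le Aq$,
\[
\max_{l\le k_A}\Big|\sum_{0\le j<n}c_j(j/n)^l\Big|\ge\gamma_A\sqrt q .
\]
\end{lem}

\begin{proof}
Fix a nonzero smooth function $w$ supported in $(0,1)$. By Parseval's identity, there is $\tau$ with $|\sum_jc_jw(j/q)e(j\tau)|\ge c\sqrt q$. Write $\tau\equiv h\beta+\tau'$ with $0\le h<q$ and $|\tau'|\le2/q$. The sequence $c_{j+h}$ is a unimodular multiple of $c_je(jh\beta)$. Hence
\[
\Big|\sum_{0\le j<n}c_jW(j/n)\Big|\ge c\sqrt q,\qquad W(\xi)=w\Big(\frac{n\xi-h}q\Big)e(n\xi\tau').
\]
The $C^2$ norm of $W$ is bounded in terms of $A$. So $W$ can be approximated in $C^1[0,1]$, to any prescribed accuracy, by a polynomial whose degree and coefficients are bounded in terms of $A$ and the accuracy. By \eqref{eq:HL} and summation by parts, a suitable accuracy, depending only on $A$, changes the sum by at most $c\sqrt q/2$.
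\end{proof}

\begin{lem}\label{lem:long}
There are $k$ and $\sigma>0$ such that, for large $q$, no $x$ has a $k$-flat time $n$ with
\[
2\le n/q\le\max\big\{16,\ \min\{(q^+/q)^{1/2},\,q^\sigma\}\big\}.
\]
\end{lem}

\begin{proof}
Let $k_2,\gamma_2$ be as in Lemma \ref{lem:short} for $A=2$. Put $m=k_2+2$ and $\sigma=1/(8m)$. Let $\lambda=n/q$ satisfy $2\le\lambda\le\min\{(q^+/q)^{1/2},q^\sigma\}$, and suppose that $n$ is $k$-flat for some $k\ge\max\{3m,8\}$.

For $l\le k_2$, fix a polynomial $W$ of degree less than $2m$ such that $W(\xi)-\xi^l$ vanishes to order $m$ at $0$, and $W$ vanishes to order $m$ at $1$. We have $c_{j+2q}=\zeta\,e(2j\varepsilon)c_j$ with $|\zeta|=1$. Therefore
\begin{multline*}
\sum_{0\le j<n}c_j\Big(W\Big(\frac jn\Big)-\zeta\,e(2j\varepsilon)\,W\Big(\frac{j+2q}n\Big)\Big)\\
=\sum_{0\le j<2q}c_jW\Big(\frac jn\Big)-\sum_{n\le j<n+2q}c_jW\Big(\frac jn\Big).
\end{multline*}
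Since $n|\varepsilon|\le1/\lambda$, the function $e(2n\varepsilon\xi)$ is within $O(\lambda^{-m})$, in $C^1[0,1]$, of its Taylor polynomial of degree $m$. By flatness, \eqref{eq:HL} and summation by parts, the left side is $O(n^{1/k}+\lambda^{1-m}\sqrt q)$. By \eqref{eq:HL} and summation by parts again, the right side equals
\[
(2/\lambda)^l\sum_{0\le j<2q}c_j\Big(\frac j{2q}\Big)^l+O(\lambda^{-m}\sqrt q).
\]
Choosing $l$ by Lemma \ref{lem:short}, we obtain, with $C$ independent of $k$,
\[
\gamma_2\sqrt q\le C\big(\lambda^{m}n^{1/k}+\sqrt q/\lambda\big)\le C\big(q^{3/8}+\sqrt q/\lambda\big).
\]
For large $q$ this forces $\lambda\le A$, for an absolute $A\ge16$. But if also $k\ge k_A$, then Lemma \ref{lem:short} excludes all $k$-flat times with $2\le n/q\le A$, for large $q$.
\end{proof}

Suppose that $(q^+/q)^{1/2}\ge q^\sigma$ for infinitely many $q$. For those $q$, the set $E_{k,i}$ is empty whenever $q\le4^i\le q^{1+\sigma}/4$, and such $i$ have positive upper density.

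Otherwise, let $q$ be large, and let $r\ge1$ be the number of $i$ with $q\le4^i<q^+$. Then $q^+/q>4^{r-1}$, and the $l$-th of these $i$ satisfies $4^{i+1}<4^{l+1}q$. By Lemma \ref{lem:long}, $E_{k,i}$ is empty for the first $\max\{1,\lfloor(r-3)/2\rfloor\}\ge r/6$ of them. This completes the proof of Proposition \ref{prop:flat}.\qed

\section{From recurrence to ergodicity}\label{sec:erg}

Translation of $x_0$ by $\theta$ commutes with $T$ and multiplies $S_n$ by $e(\theta)$. So the group of essential values is invariant under rotations, and it is either $\{0\}$ or $\C$. Assume, for a contradiction, that it is $\{0\}$. By Fact \ref{fact}(3), there is a set $F$ with $\mu(F)>0$ such that
\begin{equation}\label{eq:gap}
x\in F\ \text{ and }\ T^nx\in F\quad\Longrightarrow\quad|S_n(x)|\notin[1,2].
\end{equation}
Given $F'\subset F$ and $x\in F'$, we call $n\ge1$ a \emph{return time} of $x$ if $T^nx\in F'$ and $|S_n(x)|<1$.

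\subsection{Return times are flat}

\begin{lem}\label{lem:returnflat}
For every $k$ there are $n_0$ and $F'\subset F$, with $\mu(F')\ge\mu(F)/2$, such that every return time $n\ge n_0$ of every $x\in F'$ is $k$-flat for $x$.
\end{lem}

\begin{proof}
Put $m=2k^2$ and $\kappa=1/(40m^2)$. Write $x+(\theta,\tau)$ for a translation in the coordinates $x_0,x_1$. The strong density theorem \cite{JMZ35} states that a measurable planar set has density $1$, along shrinking axis-parallel rectangles, at almost all of its points. By the theorems of Fubini and Egorov, there are $r_0>0$ and $F'\subset F$, with $\mu(F')\ge\mu(F)/2$, with the following property. If $x\in F'$ and $0<a,b\le r_0$, then $x+(\theta,\tau)\in F$ for all but a proportion $\kappa$ of $(\theta,\tau)\in[-a,a]\times[-b,b]$.

Let $n$ be a large return time of $x\in F'$. Put
\[
f(\tau)=\sum_{0\le j<n}c_je(j\tau),\qquad \ell_0=n^{-1-1/m}.
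\]
We have $T^n(x+(\theta,\tau))=T^nx+(\theta+n\tau,\tau)$. Let $0<\ell\le\ell_0$. Apply the density property at $x$ with $(a,b)=(n\ell,\ell)$, and at $T^nx$ with $(a,b)=(2n\ell,\ell)$. It shows that both $x+(\theta,\tau)$ and its image under $T^n$ lie in $F$, for all but a proportion $3\kappa$ of the first rectangle. Since $|S_n(x+(\theta,\tau))|=|f(\tau)|$, \eqref{eq:gap} gives
\begin{equation}\label{eq:thin}
\mathrm{Leb}\{\tau\in[-\ell,\ell]:1\le|f(\tau)|\le2\}\le6\kappa\ell<\frac{\ell}{6m^2}.
\end{equation}

Let $g$ be the Taylor polynomial of $f$ at $0$ of degree $m$. Since $|f^{(m+1)}|\le n(2\pi n)^{m+1}$, we have $|f-g|\le C_mn^{-1/m}\le1/10$ on $[-\ell_0,\ell_0]$. Suppose that $|f|$ reaches $2$ on this interval. As $|f(0)|<1$, there is a least $\ell>0$ with $\max_{[-\ell,\ell]}|f|=2$. By Markov's inequality for polynomials, $|g'|\le3m^2/\ell$ on $[-\ell,\ell]$. So $1\le|f|\le2$ on a subinterval of length $\ell/(6m^2)$, contrary to \eqref{eq:thin}.

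Thus $|g|\le3$ on $[-\ell_0,\ell_0]$. Markov's inequality now gives, for $l\le k$ and large $n$,
\[
\Big|\sum_{0\le j<n}c_j(j/n)^l\Big|=\frac{|g^{(l)}(0)|}{(2\pi n)^l}\le C_m\,n^{l/m}\le n^{1/k}.\qedhere
\]
\end{proof}

\subsection{The range of the walk}
Let $k\ge5$, and take $F'$ and $n_0$ from Lemma \ref{lem:returnflat}, applied with $2k$ in place of $k$. Fix $x$. By \eqref{eq:gap}, the relation $|S_s(x)-S_{s'}(x)|<1$ is an equivalence relation on the set $\{0\le s<N:T^sx\in F'\}$. Let $R_N(x)$ be the number of its classes.

\begin{lem}\label{lem:range}
We have $\int R_N\,d\mu\le CN^{4/k}$, with $C$ independent of $N$.
\end{lem}

\begin{proof}
Let $r(x)$ be the first return time of $x\in F'$. It is finite almost everywhere, by Proposition \ref{prop:rec} and Fact \ref{fact}(1). For $N\ge n_0$ and any $x$, we first bound the size of
\[
\mathcal A=\{0\le s<N:\ T^sx\in F',\ N\le r(T^sx)<2N\}.
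\]
For $s\in\mathcal A$ put $t(s)=s+r(T^sx)<3N$. By flatness, every polynomial $W$ of degree at most $2k$ with coefficients $O_k(1)$ satisfies
\begin{equation}\label{eq:moments}
\Big|\sum_{s\le j<t(s)}c_jW(j/N)\Big|\le C_kN^{1/k}.
\end{equation}
Divide $[0,3N)$ into $O(N^{1/k})$ intervals of length $N^{1-1/k}$. Suppose that $s,s'\in\mathcal A$ lie in one interval, and that $t(s),t(s')$ also lie in one interval. Choose $W$ of degree less than $2k$ such that $W-1$ vanishes to order $k$ at $s/N$, and $W$ vanishes to order $k$ at $t(s)/N$. These two points are at distance at least $1$, so the coefficients of $W$ are $O_k(1)$. We have $W(j/N)=1+O_k(1/N)$ on the first interval, and $W(j/N)=O_k(1/N)$ on the second. Subtracting the sums \eqref{eq:moments} for $s$ and $s'$ gives $|S_s-S_{s'}|\le C_kN^{1/k}$.

On the other hand, the points $S_s$ with $s\in\mathcal A$ are $1$-separated, because $r(T^sx)\ge N$. So each of the $O(N^{2/k})$ pairs of intervals accounts for $O_k(N^{2/k})$ elements, and $|\mathcal A|\le C_kN^{4/k}$.

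Integrating over $x$ gives $\mu\{x\in F':N\le r(x)<2N\}\le C_kN^{4/k-1}$. Summing over dyadic ranges, $\mu\{x\in F':r(x)\ge N\}\le CN^{4/k-1}$ for all $N\ge1$. The last element $s$ of each class satisfies $r(T^sx)\ge N-s$. Hence
\[
\int R_N\,d\mu\le\sum_{l=1}^N\mu\{x\in F':r(x)\ge l\}\le CN^{4/k}.\qedhere
\]
\end{proof}

\subsection{Proof of the main result}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Proposition \ref{prop:rec} and Fact \ref{fact}, it remains to derive a contradiction from \eqref{eq:gap}.

Apply Proposition \ref{prop:flat} with $\eta=\mu(F)/32$. It gives $k_0$ and $\theta>0$ such that $\{i:\mu(E_{k_0,i})\le\eta\}$ has upper density greater than $\theta$. Choose $k\ge\max\{k_0,5\}$ with $4^{4/k}<e^{\theta/32}$, and let $F'$ and $n_0$ be as in Lemma \ref{lem:range}. For infinitely many $h$, the set
\[
\cI=\{i<h:\ 4^i\ge n_0,\ \mu(E_{k_0,i})\le\eta\}
\]
has at least $\theta h$ elements. Put $N=4^h$. Given $x$, call $s\in[0,N)$ \emph{bad} if $T^sx\in E_{k_0,i}$ for more than $|\cI|/8$ values of $i\in\cI$. The expected proportion of bad $s$ is at most $8\eta$.

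Fix $x$ and one of its classes $\mathcal K$. For each $i\in\cI$ and each $4$-adic interval of length $4^{i+1}$ in $[0,N)$, mark one of its quarters. Mark the first quarter if $\mathcal K$ meets the last one, and mark the last quarter otherwise. Suppose that $s\in\mathcal K$ lies in a marked quarter at level $i$. Then it lies in a first quarter, and $T^sx$ has a return time in $[2\cdot4^i,4^{i+1}]$. By Lemma \ref{lem:returnflat}, $T^sx\in E_{k_0,i}$. So an element of $\mathcal K$ that is not bad lies in a marked quarter for at most $|\cI|/8$ levels.

For $s$ uniform in $[0,N)$, the number of such levels is binomial with parameters $|\cI|$ and $1/4$, as one sees by revealing the digits of $s$ from the top. By Hoeffding's inequality, $\mathcal K$ has at most $Ne^{-|\cI|/32}$ elements that are not bad. We sum over the classes, integrate over $x$, and use Lemma \ref{lem:range}:
\[
\frac{\mu(F)}2\le\mu(F')\le8\eta+e^{-|\cI|/32}\int R_N\,d\mu\le\frac{\mu(F)}4+C\big(4^{4/k}e^{-\theta/32}\big)^h .
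\]
Letting $h\to\infty$ gives a contradiction. So every complex number is an essential value, and $\widetilde T$ is ergodic.

Density follows from Fact \ref{fact}(4). It does not depend on $x_0$, and the sums in the statement equal $e(-x_0)S_{n+1}(x)-1$.
\end{proof}

\end{document}
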